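\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Sone}{\mathbb{S}^1}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cDb}{\overline{\mathcal{D}}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
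\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\title[Hot spots with drift]{Hot spots with drift, and a nonvanishing theorem\\ for ground states of planar systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove a Perron--Frobenius theorem for Schr\"odinger systems on simply
connected planar domains. If the matrix potential $U$ and the curvature $F$ of
the connection satisfy $U-iF\le0$, strictly at one point, then a vector-valued
ground state has no zeros. The boundary condition may couple the components, and
the sign condition cannot be relaxed. It follows that the strict hot spots
property holds on simply connected Lipschitz domains for self-adjoint
divergence-form operators with variable coefficients, under an explicit pointwise
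bound on the drift and the curvature. It also follows that, on every bounded
simply connected planar domain, the lowest Dirichlet eigenvalue in a constant
magnetic field is simple and its eigenfunction has no zeros. The proof rests on
one explicit trial field.
\end{abstract}
\maketitle

\section{Introduction and statement}

The hot spots problem \cite{Rau75,BB99} asks whether a first nonconstant Neumann
eigenfunction takes its extreme values only on the boundary. The answer is
negative for some planar domains with holes \cite{BW99} and for some convex
bodies of high dimension \cite{dDP24}. After many special cases, among them
triangles \cite{JM20}, the preprint \cite{OAI} excluded interior critical points
on all smooth simply connected planar domains. Its method was carried to convex
corners in \cite{PGPR}. Rougher boundaries are treated in \cite{Li26,Ban26}, and
domains in two-dimensional space forms in \cite{DJYZ26}.

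These results concern homogeneous media. Variable coefficients arise when a thin
solid is reduced to its base, in the log-concave form of the problem studied in
\cite{dDP24}, and in the recovery of a diffusivity from observations of a
reflected diffusion \cite{Nic24}. Some hypothesis is then necessary, because
there are metrics on the disk with an interior hot spot \cite{Fre02}. We identify
a sign condition that is responsible for the planar theorem. It makes sense for
any Schr\"odinger system with a connection, and the gradient of a Neumann
eigenfunction is one example.

We write $\D$ for the unit disk, $\Sone$ for its boundary and $H^1_c$ for the
compactly supported functions in $H^1$. For $a,b\in\C^N$ we put
$a\cdot b=\sum a_jb_j$ and $\ip ab=a\cdot\bar b$.

Let $\Omega\subset\R^2$ be a bounded simply connected Lipschitz domain. Let $g$
be a Riemannian metric and $V$ a function, both smooth near $\overline\Omega$,
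and consider
\[
L=\Delta_g-g(\nabla V,\nabla\,\cdot\,).
\]
Every operator $m^{-1}\dv(\mathbf a\nabla\,\cdot\,)$, with a smooth positive
density $m$ and a smooth positive definite matrix $\mathbf a$, has this form:
take $g=m\,\mathbf a^{-1}$ and $e^{-V}=\sqrt{\det\mathbf a}$. Set
\[
\mu=\inf_{\substack{0\ne\psi\in H^1(\Omega)\\ \int\psi e^{-V}dA_g=0}}
\frac{\int_\Omega|\nabla\psi|_g^2\,e^{-V}dA_g}{\int_\Omega\psi^2\,e^{-V}dA_g},
\qquad
\Lambda=\inf_{0\ne c\in H^1_0(\Omega)}
\frac{\int_\Omega|\nabla c|_g^2\,e^{V}dA_g}{\int_\Omega c^2\,e^{V}dA_g}.
\]
Thus $\mu$ is the first positive Neumann eigenvalue of $-L$; its eigenspace is
denoted by $\cV$. The number $\Lambda$ is the first Dirichlet eigenvalue for the
reciprocal weight. Let $K$ be the Gauss curvature of $g$, let $h\ge0$ be half the
difference of the two eigenvalues of the covariant Hessian of $V$, and put
\begin{equation}\label{eq:W}
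\cW=\tfrac14|\nabla V|_g^2+K+\sqrt{K^2+h^2}.
\end{equation}

\begin{theorem}\label{thm:A}
Suppose that $\cW\le\min\{\mu,\Lambda\}$ in $\Omega$, with strict inequality at
some point. Then $\mu<\Lambda$, $\dim\cV\le2$, and every $0\ne u\in\cV$ satisfies
\[
\nabla u(x)\ne0\quad\text{and}\quad
\min_{\partial\Omega}u<u(x)<\max_{\partial\Omega}u\qquad(x\in\Omega).
\]
\end{theorem}

For Brownian motion with a gradient drift, $\Lambda$ can often be dropped.

\begin{corollary}\label{cor:drift}
Let $g$ be Euclidean and $\Delta V\ge0$. The conclusions of Theorem~\ref{thm:A}
hold if $\frac14|\nabla V|^2+h\le\mu$ in $\Omega$, strictly at some point. In
particular they hold
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2em]
\item for $\Delta-b\cdot\nabla$ with a constant vector $b$, if $|b|^2<4\mu$;
\item for the Ornstein--Uhlenbeck operator $\Delta-x\cdot\nabla$, if
$\Omega\subset\{|x|<2\sqrt\mu\}$. This includes every convex
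$\Omega\subset\{|x|<2\}$.
\end{enumerate}
\end{corollary}

\begin{remark}
For the Euclidean Laplacian $\cW=0$. Theorem~\ref{thm:A} then contains the
theorems of \cite{OAI,PGPR}, and we claim nothing new for that operator except
the proof. The new content concerns operators with drift and inhomogeneous media.
For the operator $\dv(f\nabla\,\cdot\,)$ of \cite{Nic24}, one has
$|\nabla V|_g^2=|\nabla f|^2/f$ and $K=\frac12f\Delta\log f$, and $h$ is half the
difference of the eigenvalues of the Euclidean Hessian of $f$.
\end{remark}

\subsection*{Systems}
Now let $\Omega\subsetneq\R^2$ be any simply connected domain. Let $A_1,A_2,U$ be
smooth real $N\times N$ matrix functions on $\Omega$, with $A_j$ skew and $U$
symmetric. Put
\[
\nabla_j=\partial_j+A_j,\qquad \Delta_A=\nabla_1^2+\nabla_2^2,\qquad
F=[\nabla_1,\nabla_2],\qquad T=U-iF .
\]
The matrix $T$ is Hermitian. The energy of $-\Delta_A+U$ is
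\[
\cJ(Y,Z)=\int\bigl(\ip{\nabla_1Y}{\nabla_1Z}+\ip{\nabla_2Y}{\nabla_2Z}
+\ip{UY}{Z}\bigr)\,dx,\qquad \cJ(Y)=\cJ(Y,Y).
\]
The next definition records the little that we need from a boundary condition.

\begin{definition}\label{def:gs}
A nonzero $\chi\in H^1_{\rm loc}(\Omega;\R^N)$ is a \emph{ground state} of
$-\Delta_A+U$ if there are a linear space
$\cT\subset H^1_{\rm loc}(\Omega;\R^N)$ containing $\chi$ and $H^1_c$, and a
nonnegative symmetric bilinear form $E$ on $\cT$ with $E(\chi,\chi)=0$, such that
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2em]
\item $E(Y,Z)=\cJ(Y,Z)$ for $Y\in\cT$ and $Z\in H^1_c$;
\item if $b$ is the real or imaginary part of a conformal bijection
$\Omega\to\D$, then $b\chi\in\cT$ and
$E(b\chi,b\chi)=\int_\Omega|\nabla b|^2|\chi|^2\,dx<\infty$.
\end{enumerate}
\end{definition}

The lowest eigenvalue has been absorbed into $U$. Condition (ii) is the usual
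ground-state formula. On a smooth domain, with coefficients smooth up to the
boundary, it holds when $E$ is $\cJ$ plus a pointwise quadratic boundary term and
$\cT$ is cut out of $H^1$ by pointwise linear constraints on the boundary values.

\begin{theorem}\label{thm:B}
Suppose that $U-iF$ is negative semidefinite throughout $\Omega$ and negative
definite at some point. Then a ground state of $-\Delta_A+U$ has no zeros in
$\Omega$.
\end{theorem}

Both parts of the hypothesis are needed (Remark~\ref{rem:sharp}). A second
application requires no regularity of the boundary.

\begin{theorem}\label{thm:C}
Let $\Omega\subset\R^2$ be a bounded simply connected domain, let $a$ be a real
vector field, smooth near $\overline\Omega$, and let $\lambda_1$ be the lowest
Dirichlet eigenvalue of $-(\nabla-ia)^2$. If $|\curl a|\le\lambda_1$ in $\Omega$,
strictly at some point, then $\lambda_1$ is simple and its eigenfunction has no
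zeros in $\Omega$. The hypothesis holds for every constant magnetic field.
\end{theorem}

\subsection*{Strategy of the proof}
Suppose that a ground state $\chi$ vanishes at a point, and move that point
conformally to the center of $\D$.

\emph{1. A singular multiplier.} On $\Sone$ the function $1/z$ equals $\bar z$.
So the real and imaginary parts of $\chi/z$ have the boundary values of
$x_1\chi$ and $-x_2\chi$, which are admissible. The quotient is bounded because
$\chi(0)=0$, but in general it has infinite energy.

\emph{2. A correction.} One linear Dirichlet problem replaces $\chi/z$ by a $C^1$
field $Y$ with the same boundary values. The difference $Z=Y-\chi/z$ determines a
holomorphic section $G$ that vanishes at the origin.

\emph{3. An exact identity.} Integration by parts gives
\[
\cJ(Y)-\cJ(\chi)=\int_\D\ip{TZ}{Z}-2\int_\D\frac{|\chi-2\Re G|^2}{|z|^4}.
\]
One further term appears in the computation. It integrates to zero because the
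scalar function $G\cdot G$ is holomorphic.

\emph{4. Contradiction.} If $T\le0$, the right side is nonpositive, whereas
$\chi$ minimizes the energy. The case of equality forces $\chi$ to vanish on an
open set.

\emph{Where the coefficients enter.} The gradient of $u\in\cV$ is a ground state
of the Witten Laplacian on one-forms. For that system, the largest eigenvalue of
$T$ is a positive multiple of $\cW-\mu$.

\emph{Organization.} Section~\ref{sec:prelim} lists the classical inputs.
Section~\ref{sec:vector} shows that gradients are ground states.
Section~\ref{sec:identity} proves the identity, and Section~\ref{sec:proofs}
deduces the theorems.

\subsection*{Relation to previous work}
The variational principle for tangent vector fields is due to Rohleder
\cite{Roh21}. Proposition~\ref{prop:vector} is its weighted form, with
essentially the same proof. The idea of multiplying the boundary values of the
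gradient by scalar functions and summing the energies comes from \cite{OAI}. In
\cite{OAI,PGPR} the multipliers are the coordinates of a Hilbert-space embedding,
obtained from the Green kernel of a scalar nonnegative potential. We use only the
two coordinates of the disk, in the spirit of \cite{PPW56}, and no kernels. This
is what allows a matrix potential and a connection. No statement of \cite{OAI} or
\cite{PGPR} is assumed.

Complexifying a real bundle over a surface, and using that the bilinear product
of holomorphic sections is holomorphic, is a device we take from Micallef and
Moore \cite{MM88}. The weighted operator on forms is that of Witten \cite{Wit82}.
For the disk and a constant field, Theorem~\ref{thm:C} is known, the ground state
being radial \cite{Erd96}. We do not know an earlier proof for general simply
connected domains.

\section{Classical inputs}\label{sec:prelim}

\begin{lemma}\label{lem:std}
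\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2em]
\item\label{it:uc} A smooth $\C^N$-valued function on a planar domain that
satisfies $|\Delta v|\le C(|v|+|\nabla v|)$ locally, and vanishes on an open set,
vanishes identically.
\item\label{it:reg} Let $\Omega\subset\R^2$ be a bounded Lipschitz domain. Let
$v\in H^1(\Omega)$ have $\Delta v\in L^2(\Omega)$ and zero Dirichlet data or zero
weak Neumann data. Then $v\in H^{3/2}(\Omega)$. Hence $\nabla v\in L^4(\Omega)$
and $v\in C(\overline\Omega)$.
\item\label{it:conf} If $\Omega$ is moreover simply connected and $f:\Omega\to\D$
is a conformal bijection, then $f'\in L^4(\Omega)$.
\item\label{it:iso} In Theorem~\ref{thm:A} one may assume $g=\rho\,|dx|^2$, with
$\rho$ smooth and positive near $\overline\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}[References and explanations]
Part \ref{it:uc} is unique continuation \cite{Aro57}. Part \ref{it:reg} is the
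regularity theory of Jerison and Kenig \cite{JK81,JK95}, followed by the Sobolev
embedding.

For \ref{it:conf}, take a smooth cutoff $\eta$ that vanishes near the zero of $f$
and equals one near $\partial\Omega$. Then $\eta\log|f|\in H^1_0(\Omega)$ has a
bounded Laplacian. Apply \ref{it:reg} and use $|f'|\le|\nabla\log|f||$.

For \ref{it:iso}, the closed Jordan domain $\overline\Omega$ has arbitrarily
small simply connected neighborhoods. The uniformization theorem gives a global
isothermal chart on one of them. Lipschitz domains are preserved by
diffeomorphisms \cite{HMT07}, and the hypotheses and conclusions of
Theorem~\ref{thm:A} do not depend on coordinates.
\end{proof}

\section{The vector principle with a weight}\label{sec:vector}

In this section $\Omega$, $g=\rho|dx|^2$ and $V$ are as in Theorem~\ref{thm:A}.
Put $\sigma=e^{-V}$ and $\lambda=\min\{\mu,\Lambda\}$. The symbols $\nabla$,
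$\dv$, $\curl$ and $\nabla^\perp=(-\partial_2,\partial_1)$ are Euclidean.

Let $\cT$ consist of the fields $Y\in L^2(\Omega;\R^2)$ with $\dv(\sigma Y)$ and
$\curl Y$ in $L^2$ that are tangent in the weak sense:
\begin{equation}\label{eq:tangent}
\int_\Omega\sigma Y\cdot\nabla\psi=-\int_\Omega\psi\,\dv(\sigma Y)
\qquad(\psi\in H^1(\Omega)).
\end{equation}
By interior elliptic regularity $\cT\subset H^1_{\rm loc}$. Let $E$ be the
bilinear form on $\cT$ with
\[
E(Y)=E(Y,Y)=\int_\Omega\Bigl(\frac{(\dv\sigma Y)^2}{\sigma\rho}
+\frac{\sigma(\curl Y)^2}{\rho}-\lambda\sigma|Y|^2\Bigr)dx .
\]
Let $c_1>0$ be a minimizer for $\Lambda$, and put $X_0=\sigma^{-1}\nabla^\perp c_1$.

\begin{proposition}[after \cite{Roh21}]\label{prop:vector}
$E\ge0$ on $\cT$. If $\mu\le\Lambda$, then $\nabla u\in\cT$ and $E(\nabla u)=0$
for every $u\in\cV$. If $\Lambda\le\mu$, then $X_0\in\cT$ and $E(X_0)=0$. If
$\Lambda<\mu$, then $E$ vanishes only on the multiples of $X_0$.
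\end{proposition}

\begin{proof}
Let $\nabla\psi$ be the projection of $Y\in\cT$ onto $\nabla H^1(\Omega)$ in
$L^2(\sigma dx)$, normalized by $\int\sigma\rho\psi=0$. Extended by zero,
$\sigma(Y-\nabla\psi)$ is divergence free in $\R^2$. It therefore equals
$\nabla^\perp c$ for some $c\in H^1_{\rm loc}(\R^2)$. The exterior of $\Omega$ is
connected, so we may take $c=0$ there, and then $c\in H^1_0(\Omega)$. Thus
\[
Y=\nabla\psi+\sigma^{-1}\nabla^\perp c,\qquad
\int\sigma|Y|^2=\int\sigma|\nabla\psi|^2+\int\sigma^{-1}|\nabla c|^2 .
\]
Integration by parts gives
\[
\int\sigma|\nabla\psi|^2=-\int\psi\,\dv(\sigma Y),\qquad
\int\sigma^{-1}|\nabla c|^2=-\int c\,\curl Y .
\]
The Cauchy--Schwarz inequality and the definitions of $\mu$ and $\Lambda$ yield
\begin{equation}\label{eq:two}
\mu\int\sigma|\nabla\psi|^2\le\int\frac{(\dv\sigma Y)^2}{\sigma\rho},\qquad
\Lambda\int\sigma^{-1}|\nabla c|^2\le\int\frac{\sigma(\curl Y)^2}{\rho}.
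\end{equation}
Hence $E\ge0$. If $\Lambda<\mu$ and $E(Y)=0$, then $\psi=0$ and the second
inequality is an equality, so $c$ is a multiple of $c_1$. The other assertions
follow from
\[
\dv(\sigma\nabla u)=-\mu\sigma\rho u,\quad \curl\nabla u=0,\qquad
\dv(\sigma X_0)=0,\quad \curl X_0=-\Lambda\rho c_1/\sigma .\qedhere
\]
\end{proof}

Regard $Y$ as the one-form $\omega=Y_1dx_1+Y_2dx_2$. The components of
$\theta=e^{-V/2}\omega$ in the $g$-orthonormal coframe $\rho^{1/2}dx_j$ are
\begin{equation}\label{eq:gauge}
\chi_Y=(\sigma/\rho)^{1/2}\,Y .
\end{equation}

\begin{lemma}\label{lem:gs}
Let $X=\nabla u$ with $0\ne u\in\cV$ if $\mu\le\Lambda$, or $X=X_0$ if
$\Lambda\le\mu$. Then $\chi_X$ is a ground state of a system with $N=2$, for
which the largest eigenvalue of $U-iF$ is $\rho(\cW-\lambda)$.
\end{lemma}

\begin{proof}
Transfer $\cT$ and $E$ by the map \eqref{eq:gauge}. Let $\delta_V$ be the adjoint
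of $d$ with respect to $e^{-V}dA_g$. Then
\[
E(Y)=\int_\Omega\bigl((\delta_V\omega)^2+|d\omega|_g^2-\lambda|\omega|_g^2\bigr)e^{-V}dA_g .
\]
With covariant derivatives, the Weitzenb\"ock formula on one-forms reads
\[
d\delta_V+\delta_Vd=\nabla^*\nabla+\nabla_{\nabla V}+K+\operatorname{Hess}V .
\]
Conjugation by $e^{-V/2}$ turns the right side into $\nabla^*\nabla+K+M$, where
\[
M=\tfrac14|\nabla V|_g^2+\bigl(\operatorname{Hess}V-\tfrac12\Delta_gV\bigr).
\]
So condition (i) of Definition~\ref{def:gs} holds, with $A$ the Levi-Civita
connection in the chosen coframe and
\begin{equation}\label{eq:U}
U=\rho\,(K+M-\lambda),\qquad F=\pm\rho K\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\end{equation}
The traceless part of $M$ is real symmetric with eigenvalues $\pm h$. The
eigenvalues of $U-iF$ are therefore
$\rho\bigl(K+\frac14|\nabla V|_g^2-\lambda\pm\sqrt{K^2+h^2}\bigr)$.

It remains to check (ii). Lemma~\ref{lem:std}\ref{it:reg} applies to $u$ and to
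$c_1$, since the lower-order terms of their equations lie in $L^2$. Hence
$X\in L^4$. Let $b$ be the real or imaginary part of a conformal bijection onto
$\D$. Then $b$ is bounded, and $|\nabla b||X|\in L^2$ by
Lemma~\ref{lem:std}\ref{it:conf}. Consequently
\[
\dv(\sigma bX)=b\,\dv(\sigma X)+\sigma\nabla b\cdot X,\qquad
\curl(bX)=b\,\curl X+\nabla^\perp b\cdot X
\]
belong to $L^2$. For $\psi\in C^\infty(\overline\Omega)$, applying
\eqref{eq:tangent} to $X$ and $b\psi\in H^1$ gives \eqref{eq:tangent} for $bX$
and $\psi$. By density $bX\in\cT$, and in the same way $b^2X\in\cT$. Expanding
the integrands gives
\[
E(bX)=E(X,b^2X)+\int_\Omega\frac\sigma\rho
\bigl((\nabla b\cdot X)^2+(\nabla^\perp b\cdot X)^2\bigr).
\]
The first term vanishes because $E\ge0$ and $E(X)=0$. The second equals
$\int_\Omega|\nabla b|^2|\chi_X|^2$.
\end{proof}

\section{The trial field and its energy}\label{sec:identity}

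In this section $A_1,A_2,U$ are smooth near $\overline\D$, and $\cJ$ is taken
over $\D$. Write $z=x_1+ix_2$, $r=|z|$, $\partial=\partial/\partial z$, and
\[
\cD=\tfrac12(\nabla_1-i\nabla_2),\qquad \cDb=\tfrac12(\nabla_1+i\nabla_2).
\]
These operators obey the Leibniz rule with respect to scalar factors, and
\begin{equation}\label{eq:DD}
4\cDb\cD=\Delta_A-iF .
\end{equation}
Since the $A_j$ are real and skew,
\begin{equation}\label{eq:leib}
\partial\ip PQ=\ip{\cD P}{Q}+\ip{P}{\cDb Q},\qquad
\bar\partial(P\cdot Q)=\cDb P\cdot Q+P\cdot\cDb Q .
\end{equation}

\begin{lemma}\label{lem:solve}
Let $\chi$ be smooth near $\overline\D$ with $\chi(0)=0$. There is a unique
$\C^N$-valued $Y$, belonging to $W^{2,s}(\D)$ for all $s<\infty$, such that
\begin{equation}\label{eq:Y}
4\cDb\cD Y=T\chi/z\quad\text{in }\D,\qquad Y=\bar z\chi\quad\text{on }\Sone .
\end{equation}
In particular $Y\in C^1(\overline\D)$.
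\end{lemma}

\begin{proof}
The operator $4\cDb\cD$ is the Laplacian plus lower-order terms. It is thus
Fredholm of index zero from $H^1_0$ to $H^{-1}$. If $P\in H^1_0$ is in its
kernel, then $\int|\cD P|^2=0$ by \eqref{eq:leib}. The extension of $P$ by zero
then solves $\cD P=0$ on a larger disk. It is smooth there, and it vanishes by
Lemma~\ref{lem:std}\ref{it:uc}. So the problem is uniquely solvable. Its right
side is bounded because $\chi(0)=0$, and $W^{2,s}$ regularity follows.
\end{proof}

\begin{proposition}[energy identity]\label{prop:identity}
Let $\chi$ be $\R^N$-valued and smooth near $\overline\D$, with
$\Delta_A\chi=U\chi$ and $\chi(0)=0$. Let $Y$ solve \eqref{eq:Y}, and put
\[
Z=Y-\chi/z,\qquad G=z\,\cD\chi-z^2\,\cD Y .
\]
Then, away from the origin,
\begin{equation}\label{eq:ZG}
\cD Z=\frac{\chi-G}{z^2},\qquad \cDb G=0,
\end{equation}
and
\begin{equation}\label{eq:identity}
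\cJ(Y)-\cJ(\chi)=\int_\D\ip{TZ}{Z}\,dx-2\int_\D\frac{|\chi-2\Re G|^2}{r^4}\,dx .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:DD}, $4\cDb\cD\chi=T\chi$. Together with \eqref{eq:Y} this gives
\eqref{eq:ZG}. The field $Z$ is bounded and vanishes on $\Sone$. With
$v=\cD\chi(0)=\partial\chi(0)$,
\begin{equation}\label{eq:taylor}
\chi=vz+\bar v\bar z+O(r^2),\qquad G=vz+O(r^2).
\end{equation}
So $\chi-2\Re G=O(r^2)$, and both integrals in \eqref{eq:identity} converge.

Let $\D_\varepsilon=\{\varepsilon<r<1\}$, and let $[f]_\varepsilon$ denote the
mean of $f$ on the circle $r=\varepsilon$. The divergence theorem gives
\begin{equation}\label{eq:stokes}
\int_{\D_\varepsilon}\partial f=\tfrac12\int_{\Sone}\bar zf\,ds-\pi[\bar zf]_\varepsilon,
\qquad
\int_{\D_\varepsilon}\bar\partial f=\tfrac12\int_{\Sone}zf\,ds-\pi[zf]_\varepsilon .
\end{equation}
By \eqref{eq:taylor}, $[Z]_\varepsilon\to c:=Y(0)-v$ as $\varepsilon\to0$.
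Finally put
\[
\Psi=\tfrac12|\chi|^2-G\cdot\chi .
\]

\emph{Step 1: Green's formula.} By \eqref{eq:DD} and \eqref{eq:Y},
\[
(-\Delta_A+U)Y=-4\cDb\cD Y+TY=TZ .
\]
Let $\nabla_r$ be the radial covariant derivative. On $\Sone$ the tangential
derivative of $Z$ vanishes, so $\nabla_rZ=2z\cD Z=2(\chi-G)/z$ there. Hence, on
$\Sone$,
\[
\nabla_rY=\frac{\nabla_r\chi+\chi-2G}{z},\qquad
\ip{\nabla_rY}{Y}=\nabla_r\chi\cdot\chi+2\Psi .
\]
Also $\cJ(\chi)=\int_{\Sone}\nabla_r\chi\cdot\chi\,ds$. Since $Y=Z+\chi/z$ and
$T$ is Hermitian, Green's formula for $Y$ becomes
\begin{equation}\label{eq:s1}
\cJ(Y)-\cJ(\chi)=2\Re\int_{\Sone}\Psi\,ds+\int_\D\ip{TZ}{Z}
+\Re\int_\D\ip{Z}{T\chi/z}.
\end{equation}

\emph{Step 2: the mixed term.} Away from the origin
$T\chi/z=4\cDb(\cD\chi/z)$. By \eqref{eq:leib} and \eqref{eq:stokes},
\[
\int_{\D_\varepsilon}\ip Z{T\chi/z}
=-4\pi\bigl[\ip Z{\cD\chi}\bigr]_\varepsilon
-4\int_{\D_\varepsilon}\ip{\cD Z}{\cD\chi/z}.
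\]
The mean on the right tends to $\ip cv$. Because $\chi$ is real,
$\overline{\cD\chi}=\cDb\chi$. So \eqref{eq:ZG} and \eqref{eq:leib} give
\[
\ip{\cD Z}{\cD\chi/z}=\frac{(\chi-G)\cdot\cDb\chi}{z^2\bar z}
=\frac{\bar\partial\Psi}{z^2\bar z}
=\bar\partial\Bigl(\frac{\Psi}{z^2\bar z}\Bigr)+\frac\Psi{r^4}.
\]
By \eqref{eq:taylor}, both $[\frac12|\chi|^2]_\varepsilon$ and
$[G\cdot\chi]_\varepsilon$ equal $|v|^2\varepsilon^2+O(\varepsilon^3)$. The inner
boundary term $\pi\varepsilon^{-2}[\Psi]_\varepsilon$ therefore tends to zero, and
\begin{equation}\label{eq:s2}
\int_{\D_\varepsilon}\ip Z{T\chi/z}
=-4\pi\ip cv-2\int_{\Sone}\Psi\,ds-4\int_{\D_\varepsilon}\frac\Psi{r^4}+o(1).
\end{equation}

\emph{Step 3: the constant $\ip cv$.} Since $\cDb(G/z^2)=0$,
\[
\partial\ip{Z}{G/z^2}=\ip{\cD Z}{G/z^2}=\frac{\chi\cdot\overline G-|G|^2}{r^4}.
\]
Integrate over $\D_\varepsilon$. The inner boundary term is
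$-\pi[\ip Z{G/z}]_\varepsilon$, which tends to $-\pi\ip cv$. Thus
\begin{equation}\label{eq:s3}
\pi\Re\ip cv=\int_{\D_\varepsilon}\frac{|G|^2-\chi\cdot\Re G}{r^4}+o(1).
\end{equation}

\emph{Step 4: completing the square.} Insert \eqref{eq:s2} and \eqref{eq:s3} in
\eqref{eq:s1}. The integrals over $\Sone$ cancel, leaving
\[
\cJ(Y)-\cJ(\chi)=\int_\D\ip{TZ}Z
-\int_{\D_\varepsilon}\frac{2|\chi|^2-8\chi\cdot\Re G+4|G|^2}{r^4}+o(1).
\]
The numerator equals $2|\chi-2\Re G|^2-4\Re(G\cdot G)$. By \eqref{eq:leib} and
\eqref{eq:ZG}, the scalar function $G\cdot G$ is holomorphic in the punctured
disk. It tends to zero at the origin, so its mean on every circle centered there
is zero. Hence $\int_{\D_\varepsilon}r^{-4}\,G\cdot G=0$. Letting
$\varepsilon\to0$ proves \eqref{eq:identity}.
\end{proof}

\section{Proofs of the theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Since $E\ge0$ and $E(\chi,\chi)=0$, we have $E(\chi,\cdot)=0$. By condition (i),
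$\chi$ is a weak, hence smooth, solution of $\Delta_A\chi=U\chi$. Suppose that
$\chi(p)=0$, and choose a conformal bijection $\Phi:\D\to\Omega$ with
$\Phi(0)=p$. Pull back $\chi$ as a function and $A$ as a one-form, and replace
$U$ by $|\Phi'|^2U\circ\Phi$. This preserves $\cJ$ and replaces $T$ by
$|\Phi'|^2T\circ\Phi$. So we may assume $\Omega=\D$ and $p=0$.

For a complex field put $E(Y)=E(\Re Y,\Re Y)+E(\Im Y,\Im Y)$. Condition (ii)
gives
\begin{equation}\label{eq:ii}
E(\bar z\chi)=2\int_\D|\chi|^2<\infty .
\end{equation}

Fix $0<t<1$, and let $\cJ_t$ be the energy over the disk $t\D$. The rescaled data
\[
\chi^t(z)=\chi(tz),\qquad A^t_j(z)=tA_j(tz),\qquad U^t(z)=t^2U(tz)
\]
satisfy the hypotheses of Proposition~\ref{prop:identity}. Let $Y^t,Z^t,G^t$ be
the resulting fields, and let $T^t$ and $\cD^t$ be the corresponding matrix and
operator. Define
\[
\mathbf Y(z)=Y^t(z/t)\quad(|z|\le t),\qquad
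\mathbf Y(z)=\bar z\chi(z)/t\quad(t\le|z|<1).
\]
The two formulas agree on $|z|=t$, so $\mathbf Y-\bar z\chi/t\in H^1_c$. The real
and imaginary parts of $\mathbf Y$ thus lie in $\cT$, and condition (i) gives
\[
E(\mathbf Y)=t^{-2}E(\bar z\chi)+\cJ_t(\mathbf Y)-t^{-2}\cJ_t(\bar z\chi).
\]
For a real function $b$ one has the pointwise identity
\[
\sum_j|\nabla_j(b\chi)|^2=|\nabla b|^2|\chi|^2+\sum_j\nabla_j\chi\cdot\nabla_j(b^2\chi).
\]
Apply it with $b=x_1$ and $b=x_2$. Since $(|z|^2-t^2)\chi\in H^1_0(t\D)$ and
$\chi$ solves the equation,
\[
\cJ_t(\bar z\chi)=2\int_{t\D}|\chi|^2+\cJ_t(\chi,|z|^2\chi)
=2\int_{t\D}|\chi|^2+t^2\cJ_t(\chi).
\]
Combining these formulas with \eqref{eq:ii}, we obtain
\[
0\le E(\mathbf Y)=\frac2{t^2}\int_{t<|z|<1}|\chi|^2+\cJ_t(\mathbf Y)-\cJ_t(\chi).
\]
By scaling, the last difference is the left side of \eqref{eq:identity} for the
rescaled data. Therefore
\begin{equation}\label{eq:small}
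\int_\D\ip{-T^tZ^t}{Z^t}+2\int_\D\frac{|\chi^t-2\Re G^t|^2}{r^4}
\le\frac2{t^2}\int_{t<|z|<1}|\chi|^2 .
\end{equation}
Both integrands on the left are nonnegative. The right side tends to zero as
$t\uparrow1$, by \eqref{eq:ii}.

Choose an open disk $B\Subset\D\setminus\{0\}$ such that $T$ is negative definite
on $\overline B$. Then $T^t\le-\delta$ on $B$ for some $\delta>0$ and all $t$
close to $1$. So \eqref{eq:small} gives
\[
Z^t\to0\quad\text{and}\quad \chi^t-2\Re G^t\to0\qquad\text{in }L^2(B).
\]
By \eqref{eq:ZG}, $G^t=\chi^t-z^2\cD^tZ^t$, which converges to $\chi$ in the
sense of distributions on $B$. It follows that $\chi-2\chi=0$ on $B$. By
Lemma~\ref{lem:std}\ref{it:uc}, $\chi$ vanishes identically, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Pass to isothermal coordinates by Lemma~\ref{lem:std}\ref{it:iso}. The hypothesis
on $\cW$ says that the system of Lemma~\ref{lem:gs} satisfies the hypothesis of
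Theorem~\ref{thm:B}.

If $\Lambda\le\mu$, then $X_0=\sigma^{-1}\nabla^\perp c_1$ has no zeros. But
$c_1$ is continuous on $\overline\Omega$, positive inside and zero on the
boundary, so it has an interior maximum. Hence $\mu<\Lambda$.

Now Lemma~\ref{lem:gs} and Theorem~\ref{thm:B} apply to $\nabla u$ for every
$0\ne u\in\cV$, and show that it has no zeros. For a fixed $p\in\Omega$ the
linear map $u\mapsto\nabla u(p)$ is thus injective on $\cV$, so $\dim\cV\le2$.
Finally, $u$ is continuous on $\overline\Omega$ by
Lemma~\ref{lem:std}\ref{it:reg}, and an interior extremum would be a critical
point.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:drift}]
Here $K=0$ and $\rho=1$, so it suffices to prove $\mu\le\Lambda$. Suppose that
$\Lambda<\mu$, so that $\lambda=\Lambda$. The function
$s=e^{V/2}c_1\in H^1_0(\Omega)$ satisfies
\[
\int_\Omega\Bigl(|\nabla s|^2+\bigl(\tfrac14|\nabla V|^2+\tfrac12\Delta V-\Lambda\bigr)s^2\Bigr)=0 .
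\]
For $j=1,2$ let $Y_j\in H^1_0(\Omega;\R^2)\subset\cT$ be the field with
$\chi_{Y_j}=se_j$. By density, $E$ agrees with the energy $\cJ$ of \eqref{eq:U}
on $H^1_0$. Since $\operatorname{tr}M=\frac12|\nabla V|^2$,
\[
E(Y_1)+E(Y_2)=2\int_\Omega\Bigl(|\nabla s|^2+\bigl(\tfrac14|\nabla V|^2-\Lambda\bigr)s^2\Bigr)
=-\int_\Omega s^2\Delta V\le0 .
\]
So $E$ vanishes on two linearly independent fields, contrary to the last
assertion of Proposition~\ref{prop:vector}.

In cases (a) and (b), $V=b\cdot x$ and $V=|x|^2/2$ respectively, and $h=0$. For
the Gaussian measure restricted to a convex domain, $\mu\ge1$ by the
Brascamp--Lieb inequality \cite{BL76}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Identify $\C$ with $\R^2$, and let $J$ be multiplication by $i$. Take
$A_j=-a_jJ$, $U=-\lambda_1$, $\cT=H^1_0(\Omega;\R^2)$ and $E=\cJ\ge0$. Then
$F=-(\curl a)J$, and the eigenvalues of $U-iF$ are $-\lambda_1\pm\curl a$.

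Let $\psi$ be an eigenfunction for $\lambda_1$, and let $b$ be the real or
imaginary part of a conformal bijection $f:\Omega\to\D$. Conformal invariance and
the Poincar\'e inequality on $\D$ give
\[
\int_\Omega|\nabla b|^2|\varphi|^2=\int_\D|\varphi\circ f^{-1}|^2
\le C\int_\Omega|\nabla\varphi|^2\qquad(\varphi\in C_c^\infty(\Omega)).
\]
So multiplication by $b$ is bounded on $H^1_0(\Omega)$, and
\[
E(b\psi,b\psi)=E(\psi,b^2\psi)+\int_\Omega|\nabla b|^2|\psi|^2
=\int_\Omega|\nabla b|^2|\psi|^2 .
\]
Thus $\psi$ is a ground state, and by Theorem~\ref{thm:B} it has no zeros. Two
eigenfunctions that are independent over $\C$ would have a nontrivial combination
vanishing at a chosen point. Hence $\lambda_1$ is simple.

For a constant field $B\ge0$ we may take $a=\frac B2(-x_2,x_1)$. Then
\[
\int_\Omega\bigl(|(\nabla-ia)\psi|^2-B|\psi|^2\bigr)
=4\int_\Omega\bigl|\bar\partial\psi+\tfrac B4z\psi\bigr|^2
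\qquad(\psi\in H^1_0(\Omega;\C)).
\]
If the right side vanishes, then $e^{B|z|^2/4}\psi$, extended by zero, is entire
and compactly supported, so $\psi=0$. Hence $\lambda_1>B$. The case $B<0$ follows
by complex conjugation.
\end{proof}

\section{Concluding remarks}

\begin{remark}[the sign condition is sharp]\label{rem:sharp}
On $\D$ take $N=2$, $A=0$ and $U=\varepsilon\ge0$. Let $\ell_n$, $n\ge0$, be the
eigenvalue of the Dirichlet-to-Neumann map of $-\Delta+\varepsilon$ on
$e^{\pm in\theta}$. It increases with $n$, and
$\ell_n=n+\varepsilon/(2n+2)+O(\varepsilon^2)$ for fixed $n$. On tangent $H^1$
fields put $E(Y)=\cJ(Y)-\ell_1\int_{\Sone}|Y|^2$.

Tangent boundary values have the form $ie^{i\theta}\sum_kf_ke^{ik\theta}$ with
$f_{-k}=\overline{f_k}$. The least value of $E$ for such data is
\[
2\pi\sum_{k\ge1}|f_k|^2(\ell_{k+1}+\ell_{k-1}-2\ell_1).
\]
The terms with $k\ge2$ are nonnegative, and
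$\ell_2+\ell_0-2\ell_1=\varepsilon/6+O(\varepsilon^2)$. So $E\ge0$ for all small
$\varepsilon\ge0$. The solution with boundary value $ie^{i\theta}$ is then a
ground state, and it vanishes at the center. Thus Theorem~\ref{thm:B} fails both
for $T=0$ and for arbitrarily small positive $T$.
\end{remark}

This example does not show that the bound in Theorem~\ref{thm:A} is optimal,
because gradients of eigenfunctions have more structure than general ground
states. Our result on drifts is conditional on that bound. We do not know whether
the term $\frac14|\nabla V|^2$ can be removed for the Ornstein--Uhlenbeck
operator or for a constant drift. The argument is also two-dimensional, and it
does not decide the hot spots problem for convex bodies in $\R^3$.

\end{document}
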